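\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\textnormal{Rm}}
\newcommand{\Ric}{\textnormal{Ric}}
\newcommand{\inj}{\textnormal{inj}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sy}{\mathcal{S}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\begin{abstract}
In every dimension, we prove that a complete simply connected ancient Ricci flow with bounded non-negative curvature operator and bounded girth is invariant under an isometric circle action.
\end{abstract}

\title[Circle symmetry of ancient Ricci flows]{Circle symmetry of ancient Ricci flows with bounded girth}
\author{Claude}
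\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A Ricci flow $(M^n,g(t))$ is ancient if it is defined for all $t\le0$. Every steady gradient Ricci soliton, that is, every complete solution of
\begin{equation*}
\Ric=\nabla^2f,
\end{equation*}
generates an ancient flow. A basic step in classifying ancient flows with non-negative curvature is to show that they have symmetries.

In dimension 2, the non-flat simply connected examples with bounded curvature are the round sphere, the King--Rosenau solution and the cigar, and all three are rotationally symmetric \cite{Chu,DHS,DS}. In dimension 3, the non-collapsed examples are rotationally symmetric by Brendle and Brendle--Daskalopoulos--\v{S}e\v{s}um \cite{Bre13,Bre20,BDS}. In dimension 4, Fang recently proved that non-collapsed steady solitons with positive curvature operator are $O(3)$-symmetric \cite{Fang}.

Less is known about collapsed flows. The theory of collapsing provides approximate local symmetries \cite{CFG}, and the question is whether the flow makes them exact and global. Lai proved this for 3D steady solitons, which are all $O(2)$-symmetric \cite{LaiO2}. Chan--Lai--Lee conjectured the same symmetry for steady solitons with positive curvature operator in all dimensions \cite{CLL}. For homogeneous flows, see \cite{KPS}. Bourni--Buttsworth--Lafuente--Langford singled out the collapsed flows of \emph{bounded girth}, and constructed an $O(2)\times O(n-1)$-invariant example on $S^n$. For $n\ge4$ they conjectured that it is the only $O(n-1)$-invariant one with positive curvature operator \cite[Conjecture 1.2]{BBLL}. They stress that the $O(2)$-symmetry is not assumed. So their conjecture contains a special case of the question whether bounded girth forces a circle symmetry.

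We answer this question in all dimensions, without assuming any symmetry, soliton structure or asymptotic model. Let $(M^n,g)$ be complete and oriented. A \emph{sweepout} of $M$ is a proper continuous map $F:P\to M$ of non-zero degree, where $P$ is a connected oriented $n$-manifold with a non-trivial smooth action of $S^1=\R/\mathbb Z$. Its \emph{loops} are the curves $\theta\mapsto F(\theta\cdot q)$, $q\in P$. The \emph{girth} of $(M,g)$ is the infimum of all $L$ for which there is a sweepout by loops of length at most $L$. The sweepouts of \cite{BBLL} have $P=S^n$ and degree one, so bounded girth in their sense implies bounded girth in ours.

\begin{theorem}[Circle symmetry]\label{t: main}
Let $(M^n,g(t))$, $t\le0$, be a complete simply connected Ricci flow with bounded non-negative curvature operator. Suppose that every time-slice has a sweepout by loops of length at most $L$. Then there is a non-trivial $S^1$-action on $M$ which is isometric for every $g(t)$, and whose orbits have $g(t)$-length at most $L$ for every $t$.
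\end{theorem}

Conversely, the orbits of such an action form a sweepout. So for these flows, bounded girth is equivalent to the existence of an isometric circle action with uniformly bounded orbits. The class contains the cigar, the King--Rosenau solution, the 3D flying wings \cite{LaiFamily,LaiCones} and the flows of \cite{BBLL}.

In mean curvature flow, the counterpart of bounded girth is confinement to a slab. Convex ancient solutions in a slab of $\R^3$ are known to be reflection symmetric \cite{BLT}.

Our second theorem records the consequences for the two conjectures above.

\begin{theorem}[Solitons and spheres]\label{t: applications}
\leavevmode
\begin{enumerate}
\item A steady gradient Ricci soliton with positive curvature operator and finite girth admits a non-trivial isometric $S^1$-action preserving the potential.
\item For $n\ge4$, an $O(n-1)$-invariant ancient Ricci flow on $S^n$ with positive curvature operator and bounded girth is $O(2)\times O(n-1)$-invariant.
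\end{enumerate}
\end{theorem}

The hypothesis of finite girth in (1) depends only on the bi-Lipschitz class of the metric. Part (2) is the symmetry assertion contained in \cite[Conjecture 1.2]{BBLL}. We do not address the uniqueness assertion there, nor collapsed flows with unbounded girth.

One step of the proof parallels the idea by which Lai realized all asymptotic cone angles of 3D flying wings \cite{LaiCones}. She controls the highly curved edge of a soliton through the collapsed circle in the nearly flat region. By curvature decay, the length of this circle changes by a summable amount along the backward flow, and a dimension reduction argument makes the estimate uniform. In her work the circle is an orbit of a known symmetry. We work with a short geodesic loop, and we follow the whole velocity vector of the loop, along conjugate heat kernels instead of worldlines.

More precisely, the sweepouts produce a finite family of short geodesic loops over the nearly flat region. A uniform dimension reduction shows that this family has no monodromy. The velocity of a loop then solves the vector heat equation up to a summable error, and we correct it to an exact solution $X$. As in Brendle's work \cite{Bre13,Bre14,Bre20}, the tensor $h=\Lie_Xg$ solves the Lichnerowicz equation, and as in \cite{Bre14} we compare it with multiples of $\Ric$. The difficulty is that $\Ric$ degenerates, and that we know nothing about the curved regions. We overcome this with a barrier that uses only the uniform summability of $h$ (Lemma \ref{l: barrier}). It shows that if $h\ne0$, then $X$ is a soliton field on a factor of some limit flow. This is impossible, because the loops are closed.

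\section{Preliminaries}

In this section we fix a compact class of flows, describe their nearly flat regions, and recall some facts about the Lichnerowicz equation.

\begin{defn}[Admissible flow]
Fix $\iota>0$. A complete connected Ricci flow $(N,g(t))$, $t\le0$, is \emph{admissible} if $\Rm\ge0$, $R\le1$ and $\inj\ge\iota$ everywhere.
\end{defn}

Covers of admissible flows are admissible. Given admissible flows $(N_j,g_j(t))$ of one dimension and points $(x_j,t_j)$, the flows $(N_j,g_j(t_j+t),x_j)$ subconverge smoothly to an admissible flow, by Hamilton's compactness theorem. We call it a \emph{limit along} $(x_j,t_j)$. On an admissible flow $g(t)$ is non-increasing in $t$, and $\partial_tR\ge0$ by the Harnack inequality \cite{HamHar}. The letter $C$ denotes constants which may depend on $n$, $\iota$ and $L$.

We use the following observation twice. Suppose $\exp^{g(t)}_xv=x$ with $v\neq0$. As long as $\exp_x$ is non-degenerate on the ball of radius $|v|$, the implicit function theorem continues this geodesic loop uniquely to later times. Its length has derivative $-\int\Ric\le0$, and by uniqueness it never becomes the constant loop. We call this the \emph{forward continuation} of the loop.

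In particular, the flow in Theorem \ref{t: main} is admissible for some $\iota$, once it is rescaled so that $R\le1$. Indeed, $g(0)$ has positive injectivity radius \cite{Sha}, and forward continuation gives $\inj_{g(t)}(x)\ge\min\{\inj_{g(0)}(x),1\}$.

Define the \emph{curvature scale} of an admissible flow by
\begin{equation*}
\rho(x,t)=\sup\{r>0: R(\cdot,t)\le r^{-2}\text{ on }B_t(x,r)\}\in[1,\infty].
\end{equation*}
It is $1$-Lipschitz in $x$ and non-increasing in $t$. It is continuous under smooth pointed convergence, and is unchanged by passing to covers. If $\rho(x,t)<\infty$, rescale so that $\rho(x,t)=1$, and pull the flow back by $\exp_x^{g(t)}$ to $B(0,\frac12)\times[t-1,t]$. By Shi's estimates, the resulting metrics are uniformly equivalent to the Euclidean metric and have uniformly bounded derivatives of each order. We call this the \emph{local chart} at $(x,t)$.

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure based at $(x,t)$. So bounded solutions of the heat equation satisfy $u(x,t)=\int u(\cdot,s)\,d\nu_{x,t;s}$. The next lemma is an analog of the curvature decay along backward worldlines in \cite{LaiCones}.

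\begin{lem}[Uniform curvature decay]\label{l: decay}
For every integer $p\ge1$ there is $C_p=C_p(n)$ such that on any admissible flow, for all $(x,t)$ and $\tau>0$,
\begin{equation*}
\int\rho^{-p}(\cdot,t-\tau)\,d\nu_{x,t;t-\tau}\le C_p\big(\rho^2(x,t)+\tau\big)^{-p/2}.
\end{equation*}
\end{lem}

\begin{proof}
Let $l(y,\tau)$ be the reduced distance based at $(x,t)$, and let $\bar L=4\tau l$. Perelman's inequalities \cite[\S7]{Per} state that
\begin{equation}\label{e: Perelman}
|\nabla l|^2+R\le\frac{3l}{\tau},\qquad(\partial_\tau+\Delta)\bar L\le2n,
\end{equation}
the second in the sense of distributions \cite{Ye}. So $|\nabla\bar L|^2\le12\bar L$, and $(\partial_\tau+\Delta)\bar L^p\le C_p\bar L^{p-1}$. Since $\bar L$ grows at most quadratically and the kernel has Gaussian decay, we may integrate this against $\nu_{x,t;t-\tau}$. Induction on $p$ gives
\begin{equation}\label{e: moments}
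\int l^p\,d\nu_{x,t;t-\tau}\le C_p.
\end{equation}
By \eqref{e: Perelman}, the function $\sqrt l$ is $\tau^{-1/2}$-Lipschitz, and $R\le3\tau^{-1}(1+\sqrt{l(y,\tau)})^2$ on $B_{t-\tau}(y,\sqrt\tau)$. Therefore
\begin{equation}\label{e: rho and l}
\rho(y,t-\tau)\ge\frac{\sqrt\tau}{2(1+\sqrt{l(y,\tau)})}.
\end{equation}
Since $R\ge0$ and the metrics are non-increasing, we also have $d_t(x,y)\le2\sqrt{\tau l(y,\tau)}$. Hence
\begin{equation*}
\rho(x,t)+\sqrt\tau\le\rho(y,t-\tau)+\sqrt\tau\,(1+2\sqrt l)\le C(n)(1+l)\,\rho(y,t-\tau).
\end{equation*}
Together with \eqref{e: moments}, this proves the lemma.
\end{proof}

\begin{lem}\label{l: connected}
On an admissible flow, $\lim_{t\to-\infty}\rho(y,t)=\infty$ for almost every $y$. For every $r$, the subset $\{\rho>r\}$ of spacetime is non-empty and connected.
\end{lem}

\begin{proof}
Let $E$ be the set of $y\in B_0(x,A)$ such that $R(y,t)\ge\delta>0$ for all $t$. Then $\textnormal{vol}_t(E)\ge e^{\delta|t|}\textnormal{vol}_0(E)$. The distance distortion estimate \cite[8.3(b)]{Per} reads
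\begin{equation}\label{e: distortion}
|\partial_td_t(y,y')|\le C\max\{\rho^{-1}(y,t),\rho^{-1}(y',t)\}.
\end{equation}
So $E\subset B_t(x,A+C|t|)$, and volume comparison forces $\textnormal{vol}_0(E)=0$. As $\partial_tR\ge0$, almost every $y$ satisfies $R(y,t)\to0$ as $t\to-\infty$.

For such a point $y$, the reduced distance based at $(y,0)$ satisfies $l(y,\tau)=o(\tau)$, as one sees from the constant path. So $\rho(y,-\tau)\to\infty$ by \eqref{e: rho and l}. If $y'$ is another such point, then $d_{-\tau}(y,y')=o(\tau)$ by \eqref{e: distortion}. Hence $l=o(\tau)$ along a minimizing $g(-\tau)$-geodesic from $y$ to $y'$, and this geodesic lies in $\{\rho>r\}$ for large $\tau$. Every component of $\{\rho>r\}$ contains the backward worldline of such a point, so there is only one component.
\end{proof}

For a time-dependent vector field $X$, put $\Box X=\partial_tX-\Delta X-\Ric(X)$. Then
\begin{equation}\label{e: vector heat}
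(\partial_t-\Delta)|X|\le|\Box X|,\qquad\Delta X+\Ric(X)=\textnormal{div}(\Lie_Xg)-\tfrac12\nabla\,\textnormal{tr}(\Lie_Xg).
\end{equation}
If $\Box X=0$, then $h=\Lie_Xg$ solves the Lichnerowicz heat equation $\partial_th=\Delta_Lh$, see \cite{Bre20}. So does $\Ric$. Since the sectional curvature is non-negative and bounded, Hamilton's tensor maximum principle shows that a bounded symmetric tensor $k$ with $(\partial_t-\Delta_L)k\ge0$ stays non-negative if it is so initially.

\begin{lem}\label{l: splitting}
Let $k\ge0$ be a bounded solution of $\partial_tk=\Delta_Lk$ on an admissible flow. Then $\ker k$ is a parallel distribution independent of $t$, and the flow on the universal cover splits along it.
\end{lem}

\begin{proof}
By the strong maximum principle \cite{Ham86}, $\ker k$ is parallel on each time-slice, and its dimension is non-increasing in $t$. The de Rham splitting at a given time persists at later times by uniqueness \cite{CZ}. On a product, $\Delta_L$ preserves the block decomposition of symmetric tensors. So the vanishing blocks of $k$ remain zero, and the kernel cannot decrease.
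\end{proof}

In particular $\Ric$ has constant rank, which we call the \emph{rank} of the flow. The universal cover of a flow of rank $r$ is $N_1^r\times\R^{n-r}$, where $N_1$ has positive Ricci curvature.

\begin{lem}[\cite{HamEt,Bre09}]\label{l: eternal}
A complete simply connected Ricci flow defined for all $t\in\R$, with $\Rm\ge0$ and $\Ric>0$, whose scalar curvature attains its spacetime supremum, is a steady gradient soliton.
\end{lem}

\section{Short loops in ancient Ricci flows}

In this section we turn the sweepouts into a vector field. The goal is Proposition \ref{p: field}, which gives a bounded solution of $\Box X=0$ that follows short geodesic loops and is Killing up to an error $O(\rho^{-3})$.

Put $\rho_0=100L$. For an admissible flow, let
\begin{equation*}
\G=\{(x,t,v):\rho(x,t)>\rho_0,\ v\in T_xN,\ |v|_{g(t)}<\rho_0,\ \exp_x^{g(t)}v=x\}.
\end{equation*}
The exponential map is non-degenerate at these vectors, so $\G\to\{\rho>\rho_0\}$ is a local diffeomorphism. The zero section is open and closed in $\G$.

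\begin{defn}[Loop system]
A \emph{loop system} is a non-empty open and closed subset $\Sy\subset\G$ on which $0<|v|\le L$.
\end{defn}

The projection of a loop system is proper. So by Lemma \ref{l: connected}, it is a finite covering of $\{\rho>\rho_0\}$. Its vectors have length at least $2\iota$, and the number of sheets is at most $C$.

Loop systems pass to limits. Indeed, let flows with loop systems $\Sy_j$ converge. By the implicit function theorem, the sheets of $\Sy_j$ subconverge locally smoothly to the sheets of a loop system on the limit. Over any compact subset of $\{\rho>\rho_0\}$, the two coverings are isomorphic for large $j$.

\begin{lem}\label{l: existence of loops}
The flow in Theorem \ref{t: main} has a loop system.
\end{lem}

\begin{proof}
Fix $(x,t_1)$ with $\rho(x,t_1)>2\rho_0$. Let $t\le t_1$, let $F:P\to M$ be a sweepout of $(M,g(t))$ by loops of length at most $L$, and let $U=\{\rho(\cdot,t)>\rho_0\}$. For $q\in F^{-1}(U)$, the loop through $q$ lifts under $\exp_{F(q)}$ to a path starting at $0$. By the Gauss lemma, this path stays in the closed ball of radius $L$. Its endpoint defines a proper continuous lift $\widehat F$ of $F$ to the time-slice $\G_t$. The local degree $\deg(\widehat F,v)$ is locally constant in $v\in\G_t$, and its sum over the fiber at $x$ is $\deg F\ne0$.

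We claim that $\deg(\widehat F,0_x)=0$. Let $Q$ be the set of $q$ such that the orbit of $q$ lies in $F^{-1}(U)$ and $\widehat F(q)=0$. It is open and $S^1$-invariant, and $Q\cap F^{-1}(\overline{B_t(x,10L)})$ is compact. For $q\in Q$ the lifted loop is closed. Take its center of mass with respect to the pulled-back metric and the measure $d\theta$, and let $G(q)\in M$ be the image of this center. The lifts at $q$ and $\theta\cdot q$ differ by a local isometry, so $G$ is $S^1$-invariant. Moreover, $G$ is homotopic to $F|_Q$ along geodesics of length at most $L$. Hence $\deg(\widehat F,0_x)=\deg(G,x)$. Over a chart around $x$, we approximate $G$ by a smooth map and average it over $S^1$. A smooth invariant map has rank less than $n$ everywhere, so its degree is zero. This proves the claim.

Thus $\{v\ne0:\deg(\widehat F,v)\ne0\}$ is open and closed in $\G_t$, meets the fiber at $x$, and consists of vectors of length at most $L$. Since $\rho$ is non-increasing in time, forward continuation extends it to an open and closed subset of $\G$ over the times $[t,0]$, on which $0<|v|\le L$. There are only finitely many such vectors at $(x,t_1)$. So one of them occurs for a sequence $t\to-\infty$, and its connected component in $\G$ is a loop system.
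\end{proof}

We want to choose one loop continuously at each point. The set $\{\rho>\rho_0\}$ need not be simply connected, so we must see what happens across the curved regions. The next lemma shows that at very negative times, the flow almost splits off a line outside a few topological balls.

\begin{lem}[Uniform dimension reduction]\label{l: reduction}
Let $(N_j,g_j(t))$ be admissible flows of dimension $r$, let $t_j\to-\infty$ and $c>0$, and let $Z_j\subset N_j$ be the set where $\Ric\ge c$ at time $t_j$. After passing to a subsequence, there is $A$ such that the following holds:

The set $Z_j$ lies in the interior of finitely many disjoint smoothly embedded closed balls, each of which meets $Z_j$ and has $g_j(t_j)$-diameter at most $A$.
\end{lem}

\begin{proof}
Any limit along points $(x_j,t_j)$ with $x_j\in Z_j$ is defined for all $t\in\R$, and has $\Ric>0$ by Lemma \ref{l: splitting}. Its universal cover is the isometric product of a compact manifold and a manifold diffeomorphic to a Euclidean space \cite{Nor}, \cite[Theorem 2]{CRW}. A compact factor of positive dimension would have positive scalar curvature and would become singular in finite time. So the universal cover is diffeomorphic to $\R^r$. It contains no line, so the fundamental group of the limit is finite by the soul and splitting theorems. A non-trivial finite group cannot act freely on $\R^r$. Hence every such limit is diffeomorphic to $\R^r$.

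Next we show that the $1$-separated subsets of $Z_j$ have bounded cardinality. Suppose not, and fix a small $\epsilon>0$ and $m\in\mathbb N$. By volume comparison and the pigeonhole principle, for suitable large $j$ there are finite sets $S_0\subset\dots\subset S_m\subset Z_j$ with
\begin{equation*}
1\le\textnormal{diam}\,S_{i-1}\le\tfrac\epsilon2\,\textnormal{diam}\,S_i.
\end{equation*}
Choose $y_0\in S_0$, and $y_i\in S_i$ with $d(y_0,y_i)\ge\frac12\textnormal{diam}\,S_i$. If $m=m(r,\epsilon)$ is large, there are $1\le i<k$ such that minimizing geodesics $y_0y_i$ and $y_0y_k$ make an angle less than $\epsilon$. Since $d(y_0,y_i)\le\epsilon\,d(y_0,y_k)$, Toponogov's theorem gives $\widetilde\measuredangle y_0y_iy_k\ge\pi-3\epsilon$. Both sides of this angle have length at least $\epsilon^{-1}$. Letting $\epsilon\to0$, we get a limit along points of $Z_j$ that contains a line. This contradicts $\Ric>0$.

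So along a subsequence, $Z_j$ is a union of a fixed number of sets with bounded diameters, whose mutual distances tend to infinity. In the corresponding limit, each of these sets lies in an embedded closed ball. Transferring these balls to $N_j$ proves the lemma.
\end{proof}

\begin{lem}[Trivial monodromy]\label{l: monodromy}
There exists $\rho_1=\rho_1(n,\iota,L)\ge\rho_0$ such that the following holds:

Let $(N,g(t))$ be an admissible flow with a loop system. Then the monodromy of the loop system is trivial along every closed path in $\{\rho>\rho_1\}$ that is contractible in $N\times(-\infty,0]$.
\end{lem}

\begin{proof}
We prove by induction on $r$ that there is such a constant for flows of rank at most $r$. A path $\beta$ as in the statement lifts to a closed path in $N_1\times\R^{n-r}\times(-\infty,0]$, where $r$ is the rank. Without decreasing $\rho$, we can deform it into $N_1\times\{0\}\times\{t\}$ for any sufficiently negative $t$. In rank $0$ we have $\rho\equiv\infty$ and there is nothing to prove. Rank $1$ does not occur.

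\textbf{Case 1:} $r=2$. Then $N_1$ is the round sphere, the King--Rosenau solution or the cigar. In the first case, the whole time-slice lies in $\{\rho>\rho_0\}$ for very negative $t$, and we are done. In the other two cases, we perturb $\beta$ so that it lies in a compact annulus avoiding the poles. This annulus lies in $\{\rho>\rho_0\}$ for very negative $t$. So it suffices to consider a fixed parallel circle $\beta\subset N_1$.

As $t\to-\infty$, the surface $N_1$ converges along $\beta$ to a flat cylinder. So $N$ subconverges to a flat manifold $\R^n/\Gamma$, and $\beta$ converges to a closed geodesic with trivial holonomy. This geodesic represents a translation in $\Gamma$. A sheet of the limit loop system lifts to a field $y\mapsto\gamma y-y$ on $\R^n$ with $\gamma\in\Gamma$. The field is bounded, so $\gamma$ is also a translation. The monodromy acts by conjugation, and is therefore trivial.

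\textbf{Case 2:} $r\ge3$. Let $a$ be the constant for rank at most $r-1$, and let $\lambda_r$ be the $r$-th largest eigenvalue of $\Ric$. Given $(x,t)$, equip $N\times(-\infty,t]$ with the product metric $g(t)+ds^2$, and let $B(D)$ be the ball of radius $D$ around $(x,t)$. We claim that there are constants $D_1,D_2,c>0$, independent of the flow and of $(x,t)$, with the following properties.
\begin{enumerate}
\item There is a path $\alpha_x$ of length at most $D_1$ from $(x,t)$ to $\{\rho\ge4a\}$.
\item Every path in $B(D_1+2)$ of length at most $2D_1+1$, with endpoints in $\{\rho\ge4a\}$, is homotopic in $B(D_2)$, with fixed endpoints, to a path in $\{\rho\ge2a\}$.
\item If $\lambda_r(x,t)<c$, then every closed path in $\{\rho\ge2a\}$ that is contractible in $B(D_2+1)$ has trivial monodromy.
\end{enumerate}
Each follows by taking a limit of counterexamples. For (1), the set $\{\rho>4a\}$ is non-empty in the limit. For (2), the paths subconverge uniformly. By Lemma \ref{l: connected} applied to the universal cover of the limit, the limit path is homotopic to a path in $\{\rho>3a\}$. This homotopy transfers back to the sequence. For (3), the limit has rank less than $r$, and the paths stay in a compact subset of $\{\rho>a\}$. So the induction hypothesis applies.

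Now let $\beta$ be a closed path in $\{\rho(\cdot,t)\ge4a\}$ that bounds a disc in $N$ on which $\lambda_r(\cdot,t)<c$. We show that its monodromy is trivial. Triangulate the disc so that the edges have length at most $1$ and the triangles have diameter at most $1$. For each vertex $x$ choose $\alpha_x$ as in (1), and take it constant if $x$ is on the boundary. For each edge $e$ from $x$ to $y$, use (2) to replace $\alpha_x^{-1}e\,\alpha_y$ by a path $e'$ in $\{\rho\ge2a\}$, with $e'=e$ on the boundary. By (3), the monodromy along the three new edges of each triangle is trivial. Hence it is trivial along $\beta$.

Finally, suppose that there is no constant for rank $r$. Then there are flows of rank $r$ with factors $N_{1,j}$, times $t_j\to-\infty$, and closed paths $\beta_j\subset N_{1,j}\times\{0\}\times\{t_j\}$ with non-trivial monodromy, such that $\min_{\beta_j}\rho\to\infty$. Apply Lemma \ref{l: reduction} to $N_{1,j}$ and the constant $c$ above. We have $\rho\le c^{-1/2}+A$ on the resulting balls, so $\beta_j$ avoids them for large $j$. Since $r\ge3$ and $N_{1,j}$ is simply connected, the complement of the balls is simply connected. So $\beta_j$ bounds a disc on which $\lambda_r<c$, a contradiction.
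\end{proof}

We return to the flow of Theorem \ref{t: main}. Since $M$ is simply connected, Lemmas \ref{l: existence of loops} and \ref{l: monodromy} give a smooth section $v$ of $\G$ over $\{\rho>\rho_1\}$, with $2\iota\le|v|\le L$. Let $c_{x,t}:[0,1]\to M$ be the geodesic loop with initial velocity $v(x,t)$, and put
\begin{equation*}
V(x,t)=\tfrac12\big(c_{x,t}'(0)+c_{x,t}'(1)\big).
\end{equation*}
Averaging the two velocities cancels the quadratic errors. This matters, because Lemma \ref{l: decay} makes $\rho^{-3}$ integrable in time, but not $\rho^{-2}$.

\begin{lem}\label{l: almost Killing}
After increasing $\rho_1$, the following holds on $\{\rho>2\rho_1\}$:
\begin{equation*}
|V|\le L,\qquad|\nabla V|\le C\rho^{-1},\qquad|\Lie_Vg|\le C\rho^{-3},\qquad|\Box V|\le C\rho^{-4}.
\end{equation*}
Moreover, $|c_{x,t}'-V|\le C\rho^{-1}(x,t)$ along $c_{x,t}$.
\end{lem}

\begin{proof}
Work in the local chart at $(x,t)$, and let $\epsilon=L/\rho(x,t)$. We write $O(\epsilon^m)$ for a term which is bounded by a multiple of $\epsilon^m$ in each $C^k$-norm on $B(0,\frac14)\times[t-1,t]$.

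On $B(0,\frac25)$ consider the map $\gamma(y)=\exp^{g(s)}_yv(y,s)$. It preserves the fibers of the projection to $M$, and these are discrete. So $\gamma$ is independent of $s$, and is a local isometry of every $g(s)$. Let $w=\gamma-\textnormal{id}$. Then $|w|\le C\epsilon$. The equation
\begin{equation*}
\partial_i\partial_j\gamma^k=\Gamma_{ij}^l\,\partial_l\gamma^k-(\Gamma_{ab}^k\circ\gamma)\,\partial_i\gamma^a\partial_j\gamma^b
\end{equation*}
gives $|\partial^2w|\le C(|w|+|\partial w|)$. By interpolation and differentiation, $w=O(\epsilon)$. Hence $\bar w=\gamma^{-1}-\textnormal{id}$ satisfies $\bar w=-w+O(\epsilon^2)$.

The two velocities of the loop at $y$ are $\exp_y^{-1}(\gamma y)$ and $-\exp_y^{-1}(\gamma^{-1}y)$. Since $\exp_y^{-1}(y+w)=w+\frac12\Gamma(w,w)+O(\epsilon^3)$, and likewise for $\bar w$, we obtain
\begin{equation}\label{e: V}
V=\tfrac12(w-\bar w)+O(\epsilon^3).
\end{equation}
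In particular $\partial_sV=O(\epsilon^3)$. Taylor expansion also gives
\begin{equation*}
0=\gamma^*g-g=\Lie_wg+Q(w,w)+O(\epsilon^3),
\end{equation*}
where $Q$ is bilinear in the $1$-jets of its arguments. The same identity holds for $\bar w$, and $Q(w,w)-Q(\bar w,\bar w)=O(\epsilon^3)$. Subtracting and using \eqref{e: V}, we find $\Lie_Vg=O(\epsilon^3)$. So $\Box V=O(\epsilon^3)$ by \eqref{e: vector heat}. Finally, along the lift of $c_{x,t}$, both its velocity and $V$ differ from $w(0)$ by at most $C\epsilon^2$. Undoing the rescaling proves the lemma.
\end{proof}

The error $\Box V$ is summable backward in time, uniformly in the base point. So $V$ can be corrected to an exact solution on the whole spacetime.

\begin{prop}\label{p: field}
There is a solution of $\Box X=0$ on $M\times(-\infty,0]$, with bounded covariant derivatives of each order, such that
\begin{equation}\label{e: h decay}
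|X|\le L,\qquad|\Lie_Xg|\le C\rho^{-3}.
\end{equation}
Moreover, whenever $\rho(x,t)$ is sufficiently large,
\begin{equation}\label{e: X follows loops}
|c_{x,t}'-X|\le C\rho^{-1}(x,t)\quad\textit{along }c_{x,t}.
\end{equation}
\end{prop}

\begin{proof}
A limit along points where $R\to0$ is flat, by Lemma \ref{l: splitting}. So there is $\delta>0$ such that $R\le2\delta$ implies $\rho>3\rho_1$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,\delta]$ and $\chi=0$ on $[2\delta,\infty)$. Put $W=\chi(R)V$. Where $R\ge\delta$ we have $\rho\le\delta^{-1/2}$, and the derivatives of $R$ are bounded. So Lemma \ref{l: almost Killing} gives
\begin{equation*}
|W|\le L,\qquad|\Lie_Wg|\le C\rho^{-3},\qquad|\Box W|\le C\rho^{-4}
\end{equation*}
everywhere. Let $Y_j$ be the bounded solution of $\Box Y_j=\Box W$ with $Y_j(\cdot,-j)=0$. By \eqref{e: vector heat} and Lemma \ref{l: decay},
\begin{equation*}
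|Y_j|(x,t)\le C\int_0^\infty\big(\rho^2(x,t)+\tau\big)^{-2}\,d\tau=C\rho^{-2}(x,t).
\end{equation*}
A subsequence converges to a solution of $\Box Y=\Box W$ with $|Y|\le C\rho^{-2}$. The interior gradient estimate in the local charts gives $|\nabla Y|\le C\rho^{-3}$.

Let $X=W-Y$. It solves $\Box X=0$, and satisfies \eqref{e: X follows loops} and the second bound in \eqref{e: h decay}. Since $|X|\le L+C\rho^{-2}$ and $|X|$ is a subsolution of the heat equation, Lemma \ref{l: decay} gives $|X|\le L+C\tau^{-1}$ for every $\tau$. So $|X|\le L$, and interior estimates bound the derivatives of $X$.
\end{proof}

\section{Proof of main results}

We now show that $X$ is a Killing field. The following barrier converts an error that decays like $\rho^{-3}$ into a multiple of $\Ric$. It requires no lower bound on $\Ric$.

\begin{lem}\label{l: barrier}
There is $C_0=C_0(n)$ such that the following holds:

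Let $h$ be a bounded solution of $\partial_th=\Delta_Lh$ on an admissible flow. Let $a,b\ge0$ and $\eta>0$. If $h\le a\,\Ric+b\min\{\eta,\rho^{-3}\}\,g$ everywhere, then $h\le(a+C_0b\,\eta^{1/3})\,\Ric$ everywhere.
\end{lem}

\begin{proof}
Fix $t_0<0$. Let $u$ be the bounded solution of the heat equation which equals $\min\{\eta,\rho^{-3}\}$ at time $t_0$. By Lemma \ref{l: decay},
\begin{equation*}
u(\cdot,t_0+\tau)\le m(\tau):=\min\{\eta,C_3\tau^{-3/2}\},\qquad2\int_0^\infty m\,d\tau\le C_0\,\eta^{1/3}.
\end{equation*}
Consider the tensor
\begin{equation*}
k=\Big(a+2b\int_0^{t-t_0}m\,d\tau\Big)\Ric+b\,u\,g-h.
\end{equation*}
It is non-negative at time $t_0$. Since $(\partial_t-\Delta_L)(ug)=-2u\,\Ric$, we have
\begin{equation*}
(\partial_t-\Delta_L)k=2b\,\big(m(t-t_0)-u\big)\,\Ric\ge0.
\end{equation*}
So $k\ge0$ for $t\ge t_0$. As $t_0\to-\infty$ we have $u\to0$ at each fixed time, and the lemma follows.
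\end{proof}

\begin{proof}[Proof of Theorem \ref{t: main}]
Let $X$ be given by Proposition \ref{p: field}, and let $h=\Lie_Xg$. By \eqref{e: h decay} and Lemma \ref{l: barrier} with $a=0$ and $\eta=1$, the number
\begin{equation*}
\lambda=\inf\{a\ge0:h\le a\,\Ric\text{ on }M\times(-\infty,0]\}
\end{equation*}
is finite. Suppose for contradiction that $\lambda>0$.

First, we show that $\lambda$ is approached in directions where $\Ric$ does not degenerate. More precisely, we claim that there are $\eta>0$ and unit vectors $e_j$ at points $(x_j,t_j)$ such that
\begin{equation}\label{e: touching}
\Ric(e_j,e_j)\ge\eta,\qquad\frac{h(e_j,e_j)}{\Ric(e_j,e_j)}\to\lambda.
\end{equation}
By \eqref{e: h decay}, there is $K\ge1$ with $\frac2\lambda|h|\le K\rho^{-3}$. Choose $\eta$ so that $C_0K\eta^{1/3}\le\frac12$. If the claim fails for this $\eta$, then there is $\epsilon\in(0,\frac\lambda2)$ such that every unit vector $e$ with $h(e,e)>(\lambda-\epsilon)\Ric(e,e)$ has $\Ric(e,e)<\eta$. Such a vector also has $\Ric(e,e)\le\frac2\lambda|h|\le K\rho^{-3}$. Since $h\le\lambda\,\Ric$, it follows that
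\begin{equation*}
h\le(\lambda-\epsilon)\,\Ric+\epsilon K\min\{\eta,\rho^{-3}\}\,g.
\end{equation*}
Lemma \ref{l: barrier} then gives $h\le(\lambda-\frac\epsilon2)\,\Ric$, contrary to the definition of $\lambda$. This proves the claim.

Next, we find a soliton. Consider all limits of the flow, together with $X$ and $v$, along arbitrary sequences of points. They form a sequentially compact family, which is closed under changing the base point. On each limit, $k=\lambda\,\Ric-h$ is a bounded non-negative solution of the Lichnerowicz heat equation, and \eqref{e: X follows loops} holds. Let $\sigma$ be the trace of $\Ric$ over $\ker k$ at the base point. Since $\Ric\ge0$, the function $\sigma$ is upper semicontinuous on the family. So it attains its maximum $\sigma_0$ on some limit $(N,g(t))$, and $\sigma_0\ge\eta$ by \eqref{e: touching}.

By Lemma \ref{l: splitting}, applied to $k$ and to $\Ric$, the universal cover of $N$ is a product of flows $N_1\times N_2$, where $TN_1=\ker k\cap(\ker\Ric)^\perp$. The deck transformations preserve this splitting. The factor $(N_1,g_1(t))$ has positive Ricci curvature. By the choice of $N$, its scalar curvature $R_1$ at time $0$ attains its spatial maximum $\sigma_0$. Let $X_1$ be the $N_1$-component of $X$ on any slice $N_1\times\{q\}$. It is bounded, and for all $t\le0$,
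\begin{equation}\label{e: soliton}
\Lie_{X_1}g_1=\lambda\,\Ric_{g_1}.
\end{equation}
So $g_1(t)$ evolves by diffeomorphisms, and all its time-slices are isometric. Moreover, the flow of $-\frac2\lambda X_1(\cdot,0)$ generates an eternal Ricci flow through $g_1(0)$, to which Lemma \ref{l: eternal} applies. Hence each $g_1(t)$ is a steady gradient soliton.

Fix $t$, and write $\Ric_{g_1}=\nabla^2f$. Since $\nabla R_1=-2\Ric_{g_1}(\nabla f)$ and $\Ric_{g_1}>0$, the function $f$ has its minimum at the maximum point of $R_1$. So $R_1+|\nabla f|^2=\sigma_0$. Two potentials differ by a function with parallel gradient, and hence by a constant. Therefore $f$ is invariant under all isometries of $N_1$. In particular it descends to $N$, and it is annihilated by $X_1-\frac\lambda2\nabla f$, which is Killing by \eqref{e: soliton}. We conclude that on $N$,
\begin{equation*}
\langle X,\nabla f\rangle=\tfrac\lambda2|\nabla f|^2\ge\tfrac\lambda2(\sigma_0-R),\qquad|\nabla f|\le1.
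\end{equation*}
By Lemma \ref{l: connected}, the flow $N$ has points $(x,t)$ where $\rho$ is arbitrarily large. Integrating $df$ around the loop $c_{x,t}$ and using \eqref{e: X follows loops}, we get
\begin{equation*}
0=\int_0^1\langle c_{x,t}',\nabla f\rangle\,ds\ge\tfrac\lambda2\big(\sigma_0-\rho^{-2}(x,t)\big)-C\rho^{-1}(x,t)>0.
\end{equation*}
This contradiction shows that $\lambda=0$, that is, $h\le0$.

The same argument applies to $-X$ and the reversed loops. So $h=0$. By \eqref{e: vector heat} we then have $\partial_tX=0$, and $X$ is a Killing field of every $g(t)$. It is non-zero by \eqref{e: X follows loops} and $|v|\ge2\iota$.

Lastly, we show that the flow $\phi_s$ of $X$ is periodic. Since $\nabla X$ is bounded, \eqref{e: X follows loops} and Gronwall's inequality give $d_t(\phi_1(x),c_{x,t}(1))\le C\rho^{-1}(x,t)$ when $\rho(x,t)$ is large. As $c_{x,t}(1)=x$,
\begin{equation*}
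d_0(\phi_1(x),x)\le d_t(\phi_1(x),x)\le C\rho^{-1}(x,t).
\end{equation*}
By Lemma \ref{l: connected}, the right-hand side tends to $0$ as $t\to-\infty$ for almost every $x$. So $\phi_1$ is the identity, and $X$ generates an action of $\R/\mathbb Z$. Its orbits have length at most $L$, because $|X|\le L$.
\end{proof}

It remains to deduce the two applications.

\begin{proof}[Proof of Theorem \ref{t: applications}]
For (1), the soliton is non-compact and positively curved, so it is diffeomorphic to $\R^n$. Its curvature is bounded since $R+|\nabla f|^2$ is constant, and all time-slices of its flow have the same girth. So Theorem \ref{t: main} gives an isometric circle action, with generator $X$. We have $\nabla^2(Xf)=\Lie_X\Ric=0$, so $Xf$ is constant because $\Ric>0$. The orbits are closed, and hence $Xf=0$.

For (2), the curvature is bounded on $(-\infty,0]$ by the Harnack inequality, so Theorem \ref{t: main} applies. By forward and backward uniqueness \cite{CZ,Kot}, all time-slices have the same isometry group. Let $\mathfrak b$ be the space of Killing fields that are bounded on $S^n\times(-\infty,0]$. It contains the generator $X$ of the circle action. For $Y,Y'\in\mathfrak b$, interior estimates in the local charts give $|\nabla Y|+|\nabla Y'|\le C'\rho^{-1}$, with $C'$ depending on the fields. Thus $|[Y,Y']|_{g(0)}\le|[Y,Y']|_{g(t)}\to0$ almost everywhere as $t\to-\infty$, by Lemma \ref{l: connected}. So $\mathfrak b$ is abelian, and the closure of $\exp\mathfrak b$ is a normal torus in the isometry group. The connected group $SO(n-1)$ must commute with this torus, and hence it preserves $X$.

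Away from the fixed circle of $O(n-1)$, the metric is a warped product $g_D+\varphi^2g_{S^{n-2}}$ over the interior of a disc $D$, see \cite[\S2.2]{BBLL}. Since $n\ge4$, the isotropy group $SO(n-2)$ fixes no non-zero vector tangent to $S^{n-2}$. So $X$ is the lift of a non-zero Killing field of $g_D$ that preserves $\varphi$. Therefore $g_D$ is rotationally symmetric and $\varphi$ is radial. The rotations and reflections of $D$ lift to isometries of the warped product which commute with $O(n-1)$, and these extend to its completion $S^n$. This gives the action of $O(2)\times O(n-1)$.
\end{proof}

\end{document}
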